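# A presentation of singular Soergel bimodules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We present the 2-category of singular Bott–Samelson bimodules by generators and relations, for every Coxeter system. Over a field of characteristic zero, and in most other cases, the only relation that must be added to the Frobenius relations of Elias, Snyder and Williamson is the rank two Jones–Wenzl relation. The Zamolodchikov relations, including the one of type $H_3$, are consequences. The presentation is valid integrally in finite and affine type $A$, and the realization need not be balanced.

## 1. Introduction

### What was known

Elias and Williamson presented Soergel bimodules by generators and relations [EW]. Their relations involve one, two and three simple reflections. The three-colour (Zamolodchikov) relation of type $H_3$ was computed only in 2026, by Nechitailo [Ne] and Sandvik [Sa].

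The same problem for Williamson's 2-category of singular Soergel bimodules [Wi] has remained open. Elias, Snyder and Williamson [ESW] defined a diagrammatic 2-category with a 2-functor $\mathcal F$ to bimodules. This functor is not faithful, and the problem is to find its kernel.

- Presentations were known for dihedral groups [El1], universal Coxeter groups [ELi] and type $\tilde A_2$ [El2].
- A partial presentation in type $A$ appears in [ELo]. Finite type $A$ also has related descriptions by categorified Schur algebras and by foams [MSV, QR, KRW].
- Fell [Fe] presented the bimodules that are singular on one side only.
- Elias, Ko, Libedinsky and Patimo constructed singular double leaves and proved that $\mathcal F$ is full for balanced realizations to which Williamson's Hom formula applies [EKLP2]. Their work on core cosets [EKLP3] and on the atomic Leibniz rule [EKLP4] was directed at the two remaining steps: finding the missing relations, and proving that they suffice.

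In September 2026, Elias and Thomas [ET, §1.3] described this as a long-standing programme, and expected that further relations would be needed. They also asked for a form over $\mathbb Z[q^{\pm1}]$ with free morphism spaces.

### What is new

Section 2 defines Frobenius realizations, the 2-category $\mathsf{SBSBim}$ of singular Bott–Samelson bimodules, and a diagrammatic 2-category $\mathsf{Fr}$ whose relations are a subset of those of [ESW]. It also recalls Elias's rank two relation (JW).

**Theorem A.** *Let $(W,S)$ be a Coxeter system with a Frobenius realization over a domain $\Bbbk$. Whenever $W$ has a standard parabolic subgroup of a type in the table, assume that the listed primes are invertible in $\Bbbk$.*

| type | $B_n\ (n\ge3),\ D_n\ (n\ge 4),\ E_7,\ H_3$ | $E_6$ | $F_4$ | $E_8,\ H_4$ |
|---|---|---|---|---|
| primes | 2 | 3 | 2, 3 | 2, 3, 5 |

*Then $\mathcal F:\mathsf{Fr}/(\mathrm{JW})\to\mathsf{SBSBim}$ is an isomorphism of 2-categories.*

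Theorem A covers every Coxeter group with its real geometric representation. It places no condition on $\Bbbk$ in finite or affine type $A$.

**Theorem B.** *For an arbitrary Frobenius realization, $\mathcal F$ becomes an isomorphism after adding one further relation for each bad finitary subset of $S$ (defined in §2.1). This relation cannot be omitted for $Sp_6$ over $\mathbb Z$.*

The further relation is (6) below. It is specified as an expansion in an explicit basis; we do not give a closed formula for its coefficients.

**Corollary C.** *In each degree, the 2-morphism spaces of the presented 2-category are finitely generated projective $\Bbbk$-modules. They are free if $\Bbbk=\mathbb Z$ or $\mathbb Z[q^{\pm1}]$.*

### Method

We first show that a diagram is determined by its bimodule map if its largest region label occurs on the boundary (§3). We then treat ordinary Bott–Samelson objects by induction on width, an idea taken from [EW, §7].

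The main new step concerns the longest element of a finite parabolic subgroup $W_K$. The leading coefficients of diagrams containing a region $K$ form an ideal that is stable under Demazure operators. A Reidemeister II relation forces it to be the unit ideal. This does the work of every relation of rank at least three.

## 2. Definitions

### 2.1 Realizations

Let $V$ be a free $\Bbbk$-module of finite rank on which $W$ acts by $s(v)=v-\alpha_s^\vee(v)\alpha_s$, where $\alpha_s^\vee(\alpha_s)=2$. Put $R=\operatorname{Sym}V$ with $\deg V=2$, let $Q$ be its fraction field, and put $\partial_sf=(f-sf)/\alpha_s$.

A subset $K\subset S$ is *finitary* if $W_K$ is finite. Then $w_K$ denotes its longest element and $R^K$ its ring of invariants. We write $\doteq$ for equality up to a unit of $\Bbbk$.

The realization is *Frobenius* if the following hold for every finitary $K$.

- $W_K$ acts faithfully on $V$.
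- There is a surjective map $\partial_K:R\to R^K$ such that, for each reduced word $X=s_1\cdots s_n$ of $w_K$, we have $\partial_{s_1}\cdots\partial_{s_n}=\kappa_X\partial_K$ with $\kappa_X\in\Bbbk^\times$.

We fix the maps $\partial_K$, with $\partial_\emptyset=\mathrm{id}$ and $\partial_{\{s\}}=\partial_s$. The balanced case, where all $\kappa_X=1$, is the setting of [EKLP4]. Unbalanced examples include realizations over $\mathbb Z[q^{\pm1}]$ of the deformed affine Cartan matrix of [El2], when $V$ contains fundamental weights.

We use Demazure's theorem [De] (see also [EKLP1]), whose proof needs the braid relations only up to units. For $I\subset K$ there is a unique map $\partial^I_K:R^I\to R^K$ with $\partial_K=\partial^I_K\partial_I$, and it is a Frobenius trace. That is, $R^I$ has homogeneous bases $x_i,y_i$ over $R^K$ with $\partial^I_K(x_iy_j)=\delta_{ij}$. With $\mu^I_K=\sum x_iy_i$, one has

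$$\partial^I_K(f)=\sum_{w\in W_K/W_I}w(f/\mu^I_K),\qquad \mu^I_K\doteq\prod_r\alpha_r. \tag{1}$$

Here $r$ runs over the reflections in $W_K\setminus W_I$, and $\alpha_{wsw^{-1}}\doteq w(\alpha_s)$.

For distinct $s,t\in K$, put $I=K\setminus s$, $J=K\setminus t$ and $L=I\cap J$, and define

$$\nu^K_{st}=\mu^J_K/\mu^L_I\in R^L. \tag{2}$$

Up to a unit, this is the product of the $\alpha_r$ over the reflections in $W_K\setminus(W_I\cup W_J)$.

A finitary $K$ with $|K|\ge3$ is *bad* if some proper ideal of $R$ contains all the $\nu^K_{st}$ and is stable under $\partial_s$ for all $s\in K$.

### 2.2 Bimodules

A *path* is a sequence $X=[I_0,\dots,I_d]$ of finitary sets in which consecutive sets differ by one element. Its bimodule is

$$\mathcal FX=R^{I_0}\otimes_{R^{I_0\cup I_1}}R^{I_1}\otimes\cdots\otimes_{R^{I_{d-1}\cup I_d}}R^{I_d}.$$

The element $1^\otimes=1\otimes\cdots\otimes1$ has degree $\sum(\ell(w_{I_i})-\ell(w_{I_{i-1}}))$, summed over the descending steps.

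A *stroll* of $X$ is a sequence of cosets $c_i\in W/W_{I_i}$ with $c_0=W_{I_0}$ and with consecutive cosets nested. By Galois theory, the maps $f_0\otimes\cdots\otimes f_d\mapsto\prod c_i(f_i)$ identify $Q\otimes_{R^{I_0}}\mathcal FX$ with a product of copies of $Q$, one for each stroll. Grade this space by the last coset $c_d$.

Following Abe [Ab], we allow only the bimodule maps that preserve this grading, and call them *admissible*. Strolls concatenate after translation by $W$, so tensor products of admissible maps are admissible.

The 2-category $\mathsf{SBSBim}$ has finitary sets as objects, paths as 1-morphisms and admissible maps as 2-morphisms. If $W$ acts faithfully, distinct cosets give distinct homomorphisms $R^{I_d}\to Q$, so **every bimodule map is admissible**. The graded additive Karoubi envelope is then the usual 2-category of singular Soergel bimodules. For the same reason, all maps between paths inside one finitary set are admissible.

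### 2.3 Diagrams

The 2-category $\mathsf{Fr}$ has the same objects and 1-morphisms. Its 2-morphisms are linear combinations of planar diagrams up to isotopy. A diagram consists of transversely crossing curves coloured by $S$. Its regions are labelled by finitary sets, and crossing an $s$-coloured curve adds or removes $s$. Curves of the same colour do not cross. A region $I$ may contain boxes labelled by elements of $R^I$.

Write $Is=I\sqcup\{s\}$. Every diagram is built from boxes and the following generators.

| generator | image under $\mathcal F$ |
|---|---|
| $[Is]\to[Is,I,Is]$ | inclusion |
| $[Is,I,Is]\to[Is]$ | the trace $\partial^I_{Is}$ |
| $[I,Is,I]\to[I]$ | multiplication |
| $[I]\to[I,Is,I]$ | $1\mapsto\sum x_i\otimes y_i$ |
| descending crossing $[Ist,Is,I]\to[Ist,It,I]$ | identity of $R^I$ |

We impose three families of relations.

**(F1) One colour.** Boxes add and multiply, and a box in $R^{Is}$ slides from a region $Is$ to an adjacent region $I$. A circle in a region $Is$, with interior $I$ containing $f$, equals $\partial^I_{Is}f$. An empty circle in a region $I$, with interior $Is$, equals $\mu^I_{Is}$. The identity of $[Is,I,Is]$ equals $\sum_i x_i\circ\text{cup}\circ\text{cap}\circ y_i$.

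**(F2) Oriented Reidemeister II and III.** Two composites of descending crossings with the same source and target are equal.

**(F3) Sideways Reidemeister II.** In the notation of (2), the composite of crossings $[I,L,J]\to[I,K,J]\to[I,L,J]$ equals the box $\nu^K_{st}$ in the region $L$.

By [ESW], $\mathcal F$ is a well-defined graded 2-functor. To check (F3) in our generality, let $x_i,y_i$ be dual bases of $R^J$ over $R^K$. The composite is $f\mapsto\sum\partial^L_I(fx_i)y_i$. This equals $f\nu^K_{st}$ by (1), because $\sum w(x_i)y_i=0$ for $w\in W_K\setminus W_J$.

We write $\otimes$ for horizontal composition. Turning a diagram upside down, keeping its labels, is a degree-preserving anti-involution $\phi\mapsto\bar\phi$, called the *flip*.

By (F2) we identify all descending paths with given endpoints, and likewise all ascending paths. Let $\uparrow_K$ be the ascending path from $\emptyset$ to $K$ and $\downarrow_K$ its reverse. The *peak* $A_K={\uparrow_K}{\downarrow_K}$ has bimodule $R\otimes_{R^K}R$.

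We use one further result of [ESW, §2.1]: **for a single extension $R^{Is}\subset R^I$, the functor $\mathcal F$ is fully faithful.** Its proof works over any ring. Adjunction and the last relation of (F1) reduce the statement to closed diagrams, and these evaluate to boxes.

### 2.4 Words and the Jones–Wenzl relation

Identify $s\in S$ with the path $[\emptyset,\{s\},\emptyset]$. A *word* $X$ is a concatenation of such paths, and $|X|$ is its number of letters. The multiplication cap is the *dot* $d_s:s\to\emptyset$, of degree $1$. The trace cap gives the *merge* $j_s:ss\to s$, of degree $-1$. The relations (F1) give

$$\begin{gathered}
j_s(1\otimes\bar d_s)=1=j_s(\bar d_s\otimes1),\qquad d_s\bar d_s=\alpha_s,\qquad j_s(1\otimes f\otimes1)\bar j_s=1_s\otimes\partial_sf,\\
1_s\otimes f=s(f)\otimes1_s+\partial_s(f)\,\bar d_sd_s,
\end{gathered}\tag{3}$$

$$1_{ss}=\sum_i(1\otimes x_i\otimes1)\,\bar j_sj_s\,(1\otimes y_i\otimes1).\tag{4}$$

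Let $X=s_1\cdots s_n$ be a reduced word for $w_K$. Insert inclusion cups in the top region of $A_K$ to reach $A_K^{\otimes n}$. Then map the $i$-th factor to $s_i$ by multiplication caps. This defines a morphism

$$\iota_X:A_K\to X$$

of degree zero whose image preserves $1^\otimes$. Put $\pi_X=\kappa_X^{-1}\bar\iota_X$.

Let $m=m_{st}<\infty$, and let $D=sts\cdots$ have $m$ letters. As in [El1], two-coloured Temperley–Lieb diagrams give morphisms between alternating words. A cap is the *pitchfork* $j_s(1\otimes d_t\otimes1):sts\to s$, and a cup is its flip. Let $JW_D$ be the image of the Jones–Wenzl projector on $m-1$ strands. This projector is the combination of diagrams that is killed by all caps and in which the identity has coefficient $1$. It exists by Lemma 4.2. The Jones–Wenzl relation is

$$\iota_D\pi_D=JW_D.\tag{JW}$$

We impose it for each ordered pair $s\neq t$ with $m_{st}<\infty$. For $m=2$ the right side is $1$. For $m=3$ it is $1-\partial_s(\alpha_t)^{-1}\bar pp$, where $p$ is the pitchfork.

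## 3. Diagrams whose largest label meets the boundary

Fix a finitary $K$. A path or diagram is *$K$-supported* if all its labels are subsets of $K$. A morphism is $K$-supported if it is a combination of such diagrams.

**Lemma 3.1.** *Let $X,Y$ be $K$-supported paths with the same endpoints, one of which visits $K$. Then $\mathcal F$ maps the $K$-supported morphisms $X\to Y$ bijectively onto the bimodule maps $\mathcal FX\to\mathcal FY$.*

*Proof.* By adjunction we may assume that the source is $[K]$. Since $R^K$ acts centrally, bimodule maps $R^K\to\mathcal FY$ correspond to elements of $\mathcal FY$.

Let $P_J$ be the descending path from $K$ to $J$. For each $K$-supported path $X$ from $K$ to $J$, we define a right $R^J$-linear map

$$\gamma_X:\mathcal FX\to\operatorname{Hom}(P_J,X)$$

such that $\mathcal F\gamma_X(a)$ sends $1$ to $a$. The definition is recursive.

- $\gamma_{[K]}(f)$ is the box $f$.
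- For $X=X'[Js,J]$, put $\gamma_X(a\otimes f)=\gamma_{X'}(a)\otimes1\otimes f$.
- For $X=X'[J\setminus s,J]$, put $\gamma_X(a)=(\gamma_{X'}(a)\otimes1)(1_{P_J}\otimes u)$, where $u:[J]\to[J,J\setminus s,J]$ is the inclusion cup.

Sliding boxes shows that these maps are well defined and linear. We claim that, for every $K$-supported $\phi:X\to Y$,

$$\phi\,\gamma_X(a)=\gamma_Y(\mathcal F\phi(a)).$$

Taking $X=[K]$ and $a=1$ then proves the lemma.

The claim is stable under composition. By the recursion, it is also stable under adding identity strands on the right. So we may assume $\phi=1_{X'}\otimes g$, where $g$ is a box or generator with source $Z$. If $X'$ ends at $L$, the recursion gives

$$\gamma_{X'Z}(a\otimes z)=(\gamma_{X'}(a)\otimes1_Z)\,\gamma_{P_LZ}(1\otimes z).$$

We may therefore take $X'=P_L$.

For a box the claim is linearity, and for a descending crossing it is (F2). For a cup or cap between $M\setminus s$ and $M$, choose $P_L$ to pass through $M$. Each side of the claim is then $1_{P_M}$ tensored with a one-colour morphism. These two one-colour morphisms have the same image, so they are equal. ∎

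The lemma passes to every quotient of $\mathsf{Fr}$ through which $\mathcal F$ factors.

Call a morphism *right $s$-linear* if it has the form $\sigma\otimes1_{[\{s\},\emptyset]}$, and define *left $s$-linear* similarly. By Lemma 3.1, $\iota_X$ is the only $K$-supported morphism $A_K\to X$ that preserves $1^\otimes$. Such a morphism also exists after removing the last step of both paths. Hence $\iota_X$ and $\pi_X$ are right $s$-linear when $X$ ends in $s$. Likewise they are left $s$-linear when $X$ begins with $s$.

**Lemma 3.2.** $\pi_X\iota_X=1_{A_K}$.

*Proof.* By Lemma 3.1 and degree, $\bar\iota_X\iota_X$ is a scalar $c$. Let $\eta_X:{\uparrow_K}\to X{\uparrow_K}$ and $\eta_A:{\uparrow_K}\to A_K{\uparrow_K}$ be the $K$-supported morphisms preserving $1^\otimes$. They are made of inclusion cups and oriented crossings.

Their flips are therefore made of traces and oriented crossings. They send $1\otimes\cdots\otimes1\otimes f$ to $\partial_{s_1}\cdots\partial_{s_n}f$ and to $\partial_Kf$ respectively. Lemma 3.1 gives $(\iota_X\otimes1)\eta_A=\eta_X$. Flip this identity and precompose with $\iota_X\otimes1$. We obtain $c\,\partial_K=\partial_{s_1}\cdots\partial_{s_n}$, so $c=\kappa_X$. ∎

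For $D=sts\cdots$ and $D'=tst\cdots$ of length $m_{st}$, put

$$\beta_{st}=\iota_{D'}\pi_D:D\to D'.$$

This morphism preserves $1^\otimes$. It satisfies $\bar\beta_{st}\doteq\beta_{ts}$ and $\beta_{ts}\beta_{st}=\iota_D\pi_D$.

A *braid move* is a morphism $1\otimes\beta_{st}\otimes1$. A *rex move* $\rho$ is a composite of braid moves between reduced words. We write $\rho^*\doteq\bar\rho$ for the reverse composite.

**Lemma 3.3.** *Let $r$ be the last letter of $D'$, so that $sD'=Dr$. Then*

$$(1_s\otimes\beta_{st})(\bar j_s\otimes1)=(\beta_{ts}\otimes1_r)(1\otimes\bar j_r)\beta_{st}.\tag{5}$$

*Proof.* The split $\bar j_s$ is a cup in the first region labelled $\{s\}$. It slides past $\pi_D$, which is left $s$-linear. So each side has the form $\phi\pi_D$, where $\phi:A_{\{s,t\}}\to sD'$ is $\{s,t\}$-supported and preserves $1^\otimes$. Apply Lemma 3.1. ∎

## 4. Double leaves

Choose a reduced word $\mathbf x$ for each $x\in W$. For $s\in S$ and $e\in\{0,1\}$, choose a *step* $\lambda$ from $\mathbf xs$ to the chosen word for $xs^e$, as follows.

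If $xs>x$, the steps are:

- **U0:** $\lambda=1\otimes d_s$.
- **U1:** $\lambda$ is a rex move.

If $z=xs<x$, choose a rex move $\rho:\mathbf x\to\mathbf zs$. The steps are:

- **D0:** $\lambda=\rho^*(1\otimes j_s)(\rho\otimes1_s)$.
- **D1:** $\lambda=(1\otimes d_sj_s)(\rho\otimes1_s)$.

For a word $X=s_1\cdots s_n$ and $e\in\{0,1\}^n$, define the *light leaf* $L_e:X\to\mathbf x$ recursively by $L_e=\lambda(L_{e_1\dots e_{n-1}}\otimes1_{s_n})$. Its *terminus* is $x=s_1^{e_1}\cdots s_n^{e_n}$. A *double leaf* $X\to Y$ is a composite $\bar L_fL_e$, where $L_e$ and $L_f$ are light leaves of $X$ and $Y$ with the same terminus.

The next theorem is due to Libedinsky [Li] and Abe [Ab]. We include a version of their proof that covers our hypotheses.

**Theorem 4.1.** *For any choices, the images of the double leaves form a left $R$-basis of the admissible maps $\mathcal FX\to\mathcal FY$.*

*Proof.* Put $M=\mathcal FX$, and let $M_Q^x$ be the $x$-component of $Q\otimes_RM$. Its dimension is the number $n_x$ of sequences with terminus $x$. Choose $\delta_s\in V$ with $\partial_s\delta_s=1$.

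(i) For $e$ with terminus $x$, let $\ell_e:M\to R$ be $\mathcal FL_e$ followed by the coordinate of the unique stroll of $\mathbf x$ ending at $x$. Let $b_e\in M$ have $i$-th factor $1\otimes1$ at each U step and $\delta_{s_i}\otimes1$ at each D step.

A sequence is determined by its terminus and its pattern of U's and D's. Order the patterns lexicographically, with U before D. Then $\ell_e(b_e)=1$, and $\ell_f(b_e)=0$ for $f>e$, since $\partial_s1=0$. So the $\ell_e$ identify the image of $M$ in $M_Q^x$ with $R^{n_x}$.

(ii) Put $v_e=\mathcal F\bar L_e(1^\otimes)$. It is supported on $\{y\le x\}$. We show by induction on $|X|$ that the $v_e$ form a basis of $M$.

Assume this for $X$. For a Bruhat lower set $\Lambda$, let $M_\Lambda$ be the sub-bimodule of elements supported on $\Lambda$. By counting dimensions, the $v_e$ with terminus in $\Lambda$ form a basis of $M_\Lambda$. Thus $M$ has a filtration whose subquotients are generated by the $v_e$ and isomorphic to $R_x$, the ring $R$ with right action twisted by $x$.

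Now append a letter $s$. In $R_x\otimes_{R^s}R$, the images of $v_{e0}$ and $v_{e1}$ are, up to units and order, $1\otimes1$ and $h\otimes1-1\otimes s(\delta_s)$ for some $h\in R$. These form a basis, which completes the induction.

(iii) Put $N=\mathcal FY$. Let $\phi:M\to N$ be admissible with image in $N_\Lambda$, where $\Lambda$ is a finite lower set. Let $x$ be maximal in $\Lambda$. The induced map $M\to N_\Lambda/N_{\Lambda\setminus x}$ factors through the image of $M$ in $M^x_Q$. By (i) and (ii), it is uniquely an $R$-combination of the maps $\ell_e(\cdot)v_f$. These are the maps induced by the double leaves with terminus $x$. Subtract that combination and induct on $|\Lambda|$. ∎

Suppose that the source and target of $\phi$ are reduced words for the same element $w$. When $w=w_K$, we also allow $A_K$. Each has a single stroll ending at $w$, and $\phi$ acts on this component by a *leading coefficient* $\tau(\phi)\in R$.

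The map $\tau$ is multiplicative. It equals $1$ on $\iota_X$, $\pi_X$ and rex moves. It vanishes on the *lower* double leaves, those whose terminus is not $w$. So in Theorem 4.1 we may replace the top double leaf by any rex move, and the coefficient of that rex move is $\tau$.

For a reduced word $X$ of $w_K$, there is therefore a unique element

$$\Sigma_X=1_X+(\text{an }R\text{-combination of lower double leaves})$$

with $\mathcal F\Sigma_X=\mathcal F(\iota_X\pi_X)$. Consider the relation

$$\iota_X\pi_X=\Sigma_X.\tag{6}$$

This relation is invariant under the flip. Indeed, by Lemma 3.1, a $K$-supported morphism $\phi$ between words has $\mathcal F\phi=0$ exactly when $1_{\downarrow_K}\otimes\phi=0$. The latter condition is flip-invariant. Hence $\bar\Sigma_X=\Sigma_X$ by uniqueness.

**Lemma 4.2.** *In rank two, $\Sigma_D=JW_D$.*

*Proof.* The degree of a light leaf is the number of U0 steps minus the number of D0 steps. In an alternating word of length at most $m_{st}$, each run of D steps is preceded by U0, and D0 can only end such a run. So all degrees are nonnegative.

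A leaf of degree zero consists of U1 steps and blocks U0, D1, …, D1, D0. Each block is a nest of pitchforks, and these leaves are precisely the Temperley–Lieb cap diagrams. Hence Temperley–Lieb diagrams have linearly independent images, and $\Sigma_D$ is a $\Bbbk$-combination of them. Every pitchfork kills $1^\otimes$, so it kills $\mathcal F(\iota_D\pi_D)$. The combination is therefore killed by all caps. ∎

**Definition.** $\mathcal D$ is the quotient of $\mathsf{Fr}$ by (JW) and by (6) for one reduced word of $w_K$ for each bad $K$.

Our aim is to prove that $\mathcal F:\mathcal D\to\mathsf{SBSBim}$ is an isomorphism. We need one more operation. For $\chi:Ys\to Zs$, put

$$T_s(\chi)=(1_Z\otimes j_s)(\chi\otimes1_s)(1_Y\otimes\bar j_s).$$

The interchange law gives $T_s(\sigma'\chi\sigma)=\sigma'T_s(\chi)\sigma$ when $\sigma,\sigma'$ are right $s$-linear. By (3),

$$T_s(1\otimes f)=1\otimes\partial_sf,\qquad T_s(1\otimes\bar d_sd_s)=1.$$

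**Lemma 4.3.** *For suitable choices depending on $s$, the operator $T_s$ sends each double leaf $Ys\to Zs$ to a double leaf or to zero.*

*Proof.* Whenever $zs>z$, choose $\mathbf zs$ as the word for $zs$. Use trivial rex moves in the steps for the letter $s$. Each light leaf of $Ys$ is then $\sigma$ or $(1\otimes d_s)\sigma$, where $\sigma:Ys\to\mathbf zs$ is a right $s$-linear light leaf. Now $T_s(\bar\sigma'\sigma)=0$ and $T_s(\bar\sigma'(1\otimes\bar d_sd_s)\sigma)=\bar\sigma'\sigma$. ∎

Theorem 4.1 and Lemma 4.3 have left–right mirror images, with the same proofs. We write $T'_s$ for the mirror image of $T_s$.

## 5. The main induction

From now on we work in $\mathcal D$. A morphism between words is *elementary* if it is $1\otimes g\otimes1$, where $g$ is a box, $d_s$, $\bar d_s$, $j_s$, $\bar j_s$ or $\beta_{st}$.

Let $\mathcal G_n$ be the linear subcategory whose objects are the words of length at most $n$, generated by the elementary morphisms between these words. It is stable under the flip and contains all double leaves between its objects. Also $\mathcal G_a\otimes\mathcal G_b\subset\mathcal G_{a+b}$.

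**Proposition 5.1.** *For every $n$:*

1. *$\mathcal F$ is injective on the morphism spaces of $\mathcal G_n$.*
2. *Relation (6) holds for every reduced word $X$ of a longest element $w_K$ with $|X|\le n$.*

The case $n=0$ is trivial. Fix $n\ge1$, assume the proposition for smaller values, and write $\mathcal G=\mathcal G_{n-1}$. Call a word *long* if it has length $n$ and *short* if it has smaller length.

By Theorem 4.1, the double leaves form a basis of each morphism space of $\mathcal G$, for any choices. This has four consequences.

- **(G1)** $\mathcal G(Y,Z)=\mathcal G_k(Y,Z)$ for $k=\max(|Y|,|Z|)$. So tensoring with identities preserves $\mathcal G$, provided source and target stay short.
- **(G2)** $T_s$ preserves $\mathcal G$, by Lemma 4.3.
- **(G3)** Work in $\mathcal G$ modulo composites through words of length less than $\ell(x)$. Then every morphism to $\mathbf x$ is an $R$-combination of light leaves. Every morphism $\phi$ between reduced words for $x$ equals $\tau(\phi)\rho$, for any rex move $\rho$ between them.
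- **(G4)** Let $Z$ be short and $Zs$ not reduced. Then $1_Z$ is a sum of composites in $\mathcal G$, each passing through a word that is shorter than $Z$, or has the same length and ends in $s$.

For (G4), expand in double leaves if $Z$ is not reduced. Otherwise apply (G3) to $\rho^*\rho$, where $\rho$ is a rex move to a word ending in $s$.

### Step 1. Morphisms between long and short words

For a long word $X=X's$, consider the following morphisms from $X$ to short words:

- **(a)** $1_{X'}\otimes d_s$;
- **(b)** $(1_Z\otimes j_s)(\phi\otimes1_s)$, with $\phi\in\mathcal G(X',Zs)$;
- **(c)** $\phi\otimes1_s$, with $\phi\in\mathcal G(X',Z)$ and $|Z|\le n-2$.

Type (c) is the special case of (b) obtained from $\phi\otimes\bar d_s$. Let $\operatorname{Out}(X)$ be the span of these morphisms followed by morphisms of $\mathcal G$. Let $\operatorname{In}(X)$ be its flip. For long words $X,Y$, let

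$$\operatorname{Low}(X,Y)=\operatorname{In}(Y)\circ\operatorname{Out}(X)$$

be the span of the composites. We record three properties.

- **(O1)** $\operatorname{Out}(X)$ contains every elementary morphism and every double leaf from $X$ to a short word. For a double leaf, inspect the last step of the light leaf of $X$.
- **(O2)** If $Y's$ is long and $\theta\in\mathcal G(X',Y')$, then $\operatorname{Out}(Y's)(\theta\otimes1_s)\subset\operatorname{Out}(X's)$.
- **(O3)** Let $X=UZU'$ with $Z$ short, and let $\theta\in\mathcal G(Z,Z')$ with $|Z'|<|Z|$. Then $1_U\otimes\theta\otimes1_{U'}\in\operatorname{Out}(X)$.

In (O3), the morphism has type (c) if $U'$ is nonempty. Otherwise expand $\theta$ in double leaves and inspect the last step. We also have

$$\operatorname{Out}(X)\circ\operatorname{In}(X)\subset\mathcal G.\tag{7}$$

To see this, compose a generator with a flipped generator. If either has type (a), use (3). If both have type (b), the result has the form $T_s(\phi\bar\psi)$, and (G2) applies.

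### Step 2. Non-reduced words

*If $X$ is long and not reduced, then $1_X\in\operatorname{Low}(X,X)$.*

Write $X=X's$, decompose $1_{X'}$ by (G4), and tensor with $1_s$. A term through a shorter word is a morphism of type (c) followed by the flip of one. In a term through $Zss$, insert (4). This gives morphisms of type (b) followed by flips of such morphisms.

### Step 3. Reduced words

*Let $X,Y$ be long and reduced. Then $\operatorname{Out}(X)$ is generated over $\mathcal G$ by the dots on the letters of $X$. Both $\operatorname{Out}(X)$ and $\operatorname{Low}(X,Y)$ are spanned over $R$ by double leaves with terminus of length less than $n$.*

Consider a generator of type (b). Since $X=X's$ is reduced, $Zs$ is not a reduced word for the element represented by $X'$. So $\phi$ is a sum of composites $\phi_2\phi_1$ through words of length at most $n-2$. For each of these,

$$(1\otimes j_s)(\phi_2\phi_1\otimes1_s)=T_s(\phi_2\otimes d_s)\,(\phi_1\otimes1_s).$$

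By (G2), types (a) and (c) generate $\operatorname{Out}(X)$. Generation by dots follows by applying the same assertion for $n-1$ to the morphism $\phi$ in (c).

Next we show that $\psi(\phi\otimes1_s)$ is a combination of double leaves, for $\phi:X'\to Z$ as in (c) and $\psi\in\mathcal G$. We induct on $|Z|$. After expanding $\psi$, we may assume $\psi=\bar L'\lambda(L\otimes1_s)$, where $L:Z\to\mathbf x$ is a light leaf. Apply (G3) to $L\phi$. Its light leaf terms give double leaves. Its other terms pass through words shorter than $Z$, and the induction applies to them.

For type (a), we must treat $\bar L'(L\otimes d_s)$, where $L$ is a light leaf of $X'$. If the terminus of $L$ has length $n-1$, this is a double leaf with last step U0. Otherwise it factors through type (c).

Finally, consider $pq\in\operatorname{Low}(X,Y)$ passing through a short word $Z$, and induct on $|Z|$. After expanding $q$, we may assume that it is a light leaf $X\to\mathbf x$ with $\ell(x)\le|Z|$. By the flip of what we just proved and by (G3), $p$ is a combination of flipped light leaves and of composites through words shorter than $\mathbf x$. The former give double leaves, and the induction applies to the latter.

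### Step 4. Braid moves

*If $g:X\to Y$ is elementary and $X,Y$ are long, then $\operatorname{Out}(Y)g\subset\operatorname{Out}(X)$.*

A box on the far right commutes with everything. By (O2), the only other case to consider is $g=1_P\otimes\beta_{st}:PD\to PD'$. There are three subcases.

**$P$ is empty.** By Step 3 it suffices to consider $q\beta_{st}$, where $q$ is a dot. Let $q'\in\operatorname{Out}(D)$ be the combination of double leaves with the same image. Lemma 3.1 gives $q\iota_{D'}=q'\iota_D$. By (JW) and (7),

$$q\beta_{st}=q'\iota_D\pi_D=q'\Sigma_D\in\operatorname{Out}(D).$$

**$P$ is nonempty and $X$ is reduced.** Again it suffices to follow $g$ by a dot. A dot on $P$ commutes with $g$. For a dot on $D'$, apply (O3) with $Z=D$.

**$X$ is not reduced.** By (7) it suffices to show that $g\in\operatorname{Low}(X,Y)$. For some $r\in\{s,t\}$, the word $Pr$ is not reduced. Decompose $1_P$ by (G4). The terms through shorter words contribute elements of $\operatorname{Low}$, by (O3) and its flip. By (O2) and its flip, the other terms reduce us to the case $P=Ur$.

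After flipping and exchanging $s,t$ if necessary, we may assume $r=s$. Insert (4) on this letter and the first letter of $D$. Apart from boxes, each term consists of a merge of type (c), followed by

$$1_U\otimes\big((1_s\otimes\beta_{st})(\bar j_s\otimes1)\big).$$

By (5), this is a morphism of $\mathcal G$ followed by the flip of a generator of type (b). It therefore lies in $\operatorname{In}(Y)$.

### Step 5. Reduction to loops of rex moves

Consider a composite of elementary morphisms in $\mathcal G_n$ that meets a short word. By (O1), (7), Step 4 and their flips, it lies in $\mathcal G$, $\operatorname{Out}$, $\operatorname{In}$ or $\operatorname{Low}$, according to which of its ends are long. In particular, $\operatorname{Low}$ is an ideal among the long words. Write $\equiv$ for congruence modulo this ideal.

By (JW) and (O3), we have $\rho^*\rho\equiv1$ for every rex move $\rho$. By (3), boxes can be moved to the far left modulo $\operatorname{Low}$.

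By Step 2, a non-reduced long word is a summand of a sum of short words. So it suffices to prove injectivity when source and target are each short or reduced. If one of them is short, use the induction hypothesis or Step 3, together with Theorem 4.1.

If both are long and reduced, the morphism space is spanned over $R$ by $\operatorname{Low}$ and rex moves. Step 3 shows that $\mathcal F$ is injective on $\operatorname{Low}$. The map $\tau$ vanishes on $\operatorname{Low}$ and is $1$ on rex moves. Part 1 of the proposition is thus reduced to the statement

$$z\equiv1_X\quad\text{for every rex move }z:X\to X.\tag{8}$$

### Step 6. Longest elements

Let $X$ be a long reduced word for $w_K$. Put

$$E_X=R\cdot1_X+\operatorname{Low}(X,X).$$

This is an algebra of $K$-supported morphisms, and $\mathcal F$ is injective on it. By Step 5 it contains all boxes. It also contains all double leaves $X\to X$, ordinary or mirrored, for any choices: the top one is $\bar\rho\rho\doteq\rho^*\rho\equiv1$. Each of these families therefore spans $E_X$.

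By Lemma 4.3, $E_X$ is stable under $T_s$ if $X$ ends in $s$. It is stable under $T'_s$ if $X$ begins with $s$. The element $\Sigma_X\in E_X$ is idempotent, because its image is.

Let $\mathcal I$ be the span of the $K$-supported diagrams that contain a region labelled $K$. Each such diagram factors through a path visiting $K$. By Lemma 3.1,

$$\text{a }K\text{-supported morphism with zero image annihilates }\mathcal I\text{ on both sides.}\tag{9}$$

**Claim.** $\Sigma_X\in\mathcal I$.

*Proof.* The ring $R\otimes_{R^K}R$ acts on $E_X$ by boxes on the two sides. Consider its ideal

$$\mathfrak b=\{b: b\cdot\Sigma_X\in\mathcal I\}.$$

*The ideal $\mathfrak b$ does not depend on $X$.* For a braid move $g:X\to Y$, Lemma 3.1 gives $g\iota_X=\iota_Y$. Flipping gives $\pi_Xg^*\doteq\pi_Y$. Since $g\Sigma_Xg^*\in E_Y$, it follows that $g\Sigma_Xg^*\doteq\Sigma_Y$. Any two reduced words for $w_K$ are connected by braid moves.

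If $|K|=1$, the claim is trivial. If $|K|=2$ or $K$ is bad, a defining relation of $\mathcal D$ gives $1\in\mathfrak b$. Assume from now on that $|K|\ge3$ and that $K$ is not bad.

*The ideal $\mathfrak b$ is stable under $1\otimes\partial_s$ and $\partial_s\otimes1$ for all $s\in K$.* Choose $X$ ending in $s$. Then

$$T_s(f\otimes\Sigma_X\otimes h)=f\otimes\Sigma_X\otimes\partial_sh.$$

Indeed, both sides lie in $E_X$, and they have the same image because $\iota_X\pi_X$ is right $s$-linear. The operator $T_s$ preserves $\mathcal I$, so $\mathfrak b$ is stable under $1\otimes\partial_s$. For $\partial_s\otimes1$, choose $X$ beginning with $s$ and use $T'_s$.

It follows that

$$\mathfrak a=\{f\in R:f\otimes1\in\mathfrak b\}$$

is an ideal stable under the $\partial_s$. It is also stable under $W_K$, since $s=1-\alpha_s\partial_s$.

*If $\chi\in E_X\cap\mathcal I$, then $\tau(\chi)\in\mathfrak a$.* Put $b=\mathcal F(\pi_X\chi\iota_X)(1\otimes1)$. Then $b\cdot\Sigma_X=\Sigma_X\chi\Sigma_X\in\mathcal I$, so $b\in\mathfrak b$. Take dual bases $x_i,y_i$ of $R$ over $R^K$, and write $b=\sum b_i\otimes x_i$. Then

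$$b_i\otimes1=(1\otimes\partial_K)\big(b\,(1\otimes y_i)\big)\in\mathfrak b.$$

Hence $\tau(\chi)=\sum b_i\,w_K(x_i)\in\mathfrak a$.

*The ideal $\mathfrak a$ contains each $\nu=\nu^K_{st}$.* Take $I,J,L$ as in (2). The element $u=w_Iw_L$ has no right descent in $J$. We can therefore choose $X=X_1X_2X_3X_4$ so that $X_1$, $X_2$, $X_1X_2$ and $X_2X_3$ are reduced words for $u$, $w_L$, $w_I$ and $w_J$ respectively. Put

$$\chi=(\iota_{X_1X_2}\pi_{X_1X_2}\otimes1_{X_3X_4})\,(1_{X_1}\otimes\nu\otimes\iota_{X_2X_3}\pi_{X_2X_3}\otimes1_{X_4}).$$

By part 2 of the induction hypothesis and (O3), we have $\chi\in E_X$ and $\tau(\chi)=u(\nu)$. It remains to show that $\chi\in\mathcal I$.

Lemma 3.1 provides morphisms preserving $1^\otimes$,

$$\eta:{\uparrow_I}[I,L]\to X_1{\uparrow_L},\qquad \zeta:[L,J]{\downarrow_J}\to{\downarrow_L}X_3,$$

which are $I$-supported and $J$-supported respectively. It also gives

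$$\iota_{X_1X_2}=(1\otimes\iota_{X_2})(\eta\otimes1),\qquad \iota_{X_2X_3}=(\iota_{X_2}\otimes1)(1\otimes\zeta).$$

Cancel $\pi_{X_2}\iota_{X_2}=1$ and slide $\nu$ into the region $L$. The middle part of $\chi$ becomes

$$(\pi_{X_1X_2}\otimes1)(1\otimes\nu\otimes\iota_{X_2X_3})\doteq\bar\eta\otimes\nu\otimes\zeta.$$

By the interchange law we may apply $\bar\eta$ first and $\zeta$ last. Between them lies the path ${\uparrow_I}[I,L,J]{\downarrow_J}$, with the box $\nu$ in its middle region $L$. Relation (F3) replaces this box by a bigon labelled $K$. So $\chi\in\mathcal I$. Hence $u(\nu)\in\mathfrak a$, and $\nu\in\mathfrak a$.

Since $K$ is not bad, $\mathfrak a=R$. This proves the claim. ∎

Apply (9) twice to $\Sigma_X-\iota_X\pi_X$. This gives

$$\Sigma_X=\Sigma_X^2=\iota_X\pi_X\Sigma_X=(\iota_X\pi_X)^2=\iota_X\pi_X,$$

which is part 2 of the proposition.

Now let $z:X\to X$ be a rex move. Choose $z'\in1_X+\operatorname{Low}(X,X)$ with the same image, and put $\varepsilon=z-z'$. By Step 4, $\varepsilon\operatorname{In}(X)\subset\operatorname{In}(X)$. Since $\mathcal F$ is injective on $\operatorname{In}(X)$, we get $\varepsilon\operatorname{Low}(X,X)=0$. The claim and (9) give $\varepsilon\Sigma_X=0$. But $1_X\in\Sigma_X+\operatorname{Low}(X,X)$, so $\varepsilon=0$. This proves (8) for longest elements.

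### Step 7. Other elements

Let $w$ have length $n$ and right descent set $K$. Then $w=vw_K$ with lengths adding. By Step 6 we may assume $v\ne1$. Fix a reduced word $P$ for $v$.

By (G3) and (O3), two rex moves with the same source and target are congruent if both leave the last letter untouched. The same holds for the first letter.

For each reduced word $X$ of $w$, choose a rex move $\rho_X$ that leaves the last letter untouched and ends at a word beginning with $P$. We claim that, for each braid move $g:X\to Y$, the composite $\rho_Yg\rho_X^*$ is congruent to a rex move of the form $1_P\otimes\rho$.

The preceding paragraph shows that this claim is independent of the choices of $\rho_X$ and $\rho_Y$. It also proves the claim when $g$ leaves the last letter untouched. Otherwise $g=1_U\otimes\beta_{st}$ with $s,t\in K$. Choose a rex move $\sigma$ from $U$ to a word beginning with $P$, and take $\sigma\otimes1$ for both $\rho_X$ and $\rho_Y$. The interchange law proves the claim.

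Thus every loop of rex moves is conjugate, modulo $\operatorname{Low}$, to a loop that leaves the first letter untouched. Such a loop is congruent to $1$. This proves (8) and completes the proof of Proposition 5.1. ∎

## 6. From words to all paths

**Theorem 6.1.** *$\mathcal F:\mathcal D\to\mathsf{SBSBim}$ is an isomorphism.*

*Proof.* Fix a reduced word for each $w_K$. For a product of peaks, let $\iota$ and $\pi$ be the corresponding tensor products of the morphisms $\iota_X$ and $\pi_X$. Let $\mathcal E$ consist of the morphisms $\pi g\iota$ between products of peaks, with $g\in\bigcup_n\mathcal G_n$.

By Proposition 5.1(2), $\mathcal E$ is a monoidal subcategory. By Proposition 5.1(1) and Theorem 4.1, $\mathcal F$ maps it bijectively onto the admissible maps. Moreover:

> $(*)$ A $K$-supported morphism $\phi$ between products of peaks lies in $\mathcal E$ if its source or target visits $K$.

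To see this, let $g$ be the combination of double leaves with image $\mathcal F(\iota\phi\pi)$. Then $g$ is $K$-supported, and $\phi=\pi g\iota$ by Lemma 3.1.

Put $N_I={\downarrow_I}{\uparrow_I}$, and choose a homogeneous $p_I$ with $\partial_Ip_I=1$. By Lemma 3.1, the inclusion $R^I\to R$ and the map $f\mapsto\partial_I(p_If)$ lift to morphisms

$$u_I:[I]\to N_I,\qquad r_I:N_I\to[I],\qquad r_Iu_I=1.$$

For a path $X$ from $I$ to $J$, form $X^\sharp$ by replacing each step $[M,M']$ with $N_M[M,M']N_{M'}$. The morphisms $u$ and $r$ give $a_X:X\to X^\sharp$ and $b_X:X^\sharp\to X$ with $b_Xa_X=1$. The path ${\uparrow_I}X^\sharp{\downarrow_J}$ is a product of peaks. For $\phi:X\to Y$, put

$$\phi^\flat=1_{\uparrow_I}\otimes a_Y\phi b_X\otimes1_{\downarrow_J}.$$

Then

$$(\psi\phi)^\flat=\psi^\flat\phi^\flat,\qquad(\phi\otimes\psi)^\flat=(\phi^\flat\otimes1)(1\otimes\psi^\flat),$$

where each $1$ is the identity of a product of peaks.

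If $\phi$ is a box, a generator or the identity of one step, then $\phi^\flat\in\mathcal E$ by $(*)$. Hence $\phi^\flat\in\mathcal E$ for every $\phi$.

We can recover $\phi$ from $\phi^\flat$. First compose with $a_X$ and $b_Y$. Then tensor with $\downarrow_I$ on the left and $\uparrow_J$ on the right. Finally remove $N_I$ and $N_J$ using $u$ and $r$.

If $\mathcal F\phi=0$, then $\phi^\flat=0$, and so $\phi=0$. If $f$ is an admissible map, define $f^\flat$ by the same formula. It is admissible, so it lifts to $\mathcal E$. Applying the recovery procedure to this lift gives a lift of $f$. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** By Theorem 6.1, it suffices to show that no subset is bad. Let $|K|\ge3$, and let $\mathfrak a$ be an ideal that contains the $\nu^K_{st}$ and is stable under the $\partial_s$ for $s\in K$. It is then stable under $W_K$.

If $K$ is reducible, take $s,t$ in different components. Then $\nu^K_{st}$ is a unit.

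If $K$ has type $A$, take $s,t$ to be the end nodes. Then $\nu^K_{st}$ is a single root up to a unit, so $\mathfrak a$ contains all simple roots of $K$. For adjacent nodes $r,r'$ we have $\partial_r(\alpha_{r'})\partial_{r'}(\alpha_r)=1$. Hence $\mathfrak a=R$.

In general, $\nu^K_{st}$ divides $\mu^{K\setminus t}_K$. By (1), $\mathfrak a$ contains

$$\partial^{K\setminus t}_K(\mu^{K\setminus t}_K)=[W_K:W_{K\setminus t}]$$

for every $t\in K$. The following indices occur.

| $B_n$ | $D_n$ | $E_6$ | $E_7$ | $E_8$ | $F_4$ | $H_3$ | $H_4$ |
|---|---|---|---|---|---|---|---|
| $2^n$ | $2^{n-1}$ | 27 | 56, 576 | 240 | 24 | 12, 20 | 120 |

Under the hypothesis of Theorem A, the entries in each relevant column generate the unit ideal. ∎

**Proof of Theorem B.** The first assertion is Theorem 6.1.

For the second, take $\Bbbk=\mathbb Z$ and $V=\mathbb Z^3$, with simple roots $e_1-e_2$, $e_2-e_3$ and $2e_3$. This realization is Frobenius, because $\partial_S(e_1^5e_2^3e_3)=1$. Define $\Psi$ on diagrams to be zero if some region is labelled $S$, and to be $\mathcal F$ modulo $2$ otherwise.

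Only two relations of $\mathsf{Fr}/(\mathrm{JW})$ can have a region $S$ on one side and none on the other. They are the circle with interior $S$, and (F3) with $K=S$. Their polynomials $\mu^I_S$ and $\nu^S_{st}$ are divisible by the highest root $2e_1$. So $\Psi$ is well defined on $\mathsf{Fr}/(\mathrm{JW})$.

For a reduced word $X$ of $w_S$, we have $\Psi(\iota_X\pi_X)=0$. On the other hand, $\Sigma_X$ has no region labelled $S$, and its image fixes $1^\otimes$. So $\Psi(\Sigma_X)\neq0$, and (6) does not follow from the other relations. ∎

**Proof of Corollary C.** The recovery procedure in §6 exhibits each 2-morphism space of $\mathcal D$, up to a grading shift, as a direct summand over $\Bbbk$ of a morphism space between words. The latter is a graded free $R$-module of finite rank. Finitely generated projective modules are free over $\mathbb Z$, and also over $\mathbb Z[q^{\pm1}]$ by [Sw]. ∎

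**Further consequences.** Under the hypotheses of Theorem A, every identity between diagrams that holds in bimodules follows from (F1), (F2), (F3) and (JW). This includes the remaining relations of [ESW], the type $A$ relations of [ELo], and all Zamolodchikov relations.

By Theorem 6.1, the singular double leaves form a basis of the diagrammatic 2-category $\mathcal D$ whenever the bimodule basis theorem of [EKLP2] applies. This completes the two steps left open in [EKLP2, §1.1].
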